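\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Impersonating scatterers with polarizable dipoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which electromagnetic responses can be produced, to arbitrary
accuracy, by polarizable dipoles and by ordinary dielectrics when multiple
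scattering is taken into account. At a fixed frequency the only constraints
are reciprocity and energy balance. Any response that obeys them is
approximated, for all incident fields at once, by finitely many isotropic
dipoles placed in any prescribed ball, however small. The dipoles can be
replaced by spheres of an isotropic, nonmagnetic dielectric of high
permittivity. This remains true next to a given object, which may be
absorbing. Thus an arbitrarily small passive device can cloak the object
from the outside, or make it look like any other. We also find the compact
sets of frequencies on which causal materials can do this. They are exactly
the sets of Lebesgue measure zero. On any other compact set, the presence and
position of an object are detected with a margin that does not depend on the
materials used to disguise it.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

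A scatterer that is small compared to the wavelength acts on an
electromagnetic field as a polarizable dipole. Cassier and Guevara Vasquez
\cite{CGV} showed how to image the positions and polarizabilities of such
dipoles with an array of antennas, and estimated the resolution of the
images. Their analysis relies on the Born approximation (see also \cite{CLL}
for anisotropic media), and they offer it as a first step in finding out which
quantities can be imaged. We ask the same question when the dipoles scatter
strongly and interact. To answer it we solve the {\em characterization
problem} for the data, up to closure: we find all the responses that can be
produced, to arbitrary accuracy, by scatterers confined to a given region.

At one frequency the region leaves no trace in the answer. Every reciprocal
and passive response can be approximated by dielectric spheres inside any
ball, even when a given object sits next to that ball
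(theorem~\ref{thm.single}). With causal dispersive materials the same holds on
a compact set of frequencies if and only if the set has measure zero
(theorem~\ref{thm.multi}). It is known that exact data at one frequency
determine a smooth isotropic medium \cite{OPS}, and that fine details are
exponentially unstable in problems of this type \cite{Mandache}. Here the
instability concerns the whole image, including the position, the size and
the existence of the scatterer.

The closest results are about the responses of composites and networks.
Camar-Eddine and Seppecher found the closure of the static responses in
conduction and in elasticity \cite{CS1,CS2}. Milton and Seppecher
characterized the fixed frequency response matrices of networks \cite{MS1} and
of electromagnetic circuits \cite{MS2}, which have finitely many terminals and
use extreme values of both permittivity and permeability. Elastodynamic
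networks are treated at all frequencies in \cite{GVMO2}. From these works we
take the strategy of assembling a response from pieces of rank one. To our
knowledge the problem has not been solved before for the Maxwell equations in
open space, where all the pieces radiate and interact.

Cloaking is the case where the prescribed response is zero. Cloaks made by a
change of variables \cite{GKLU}, their isotropic approximations \cite{GT} and
their multilayer enhancements \cite{AKLLY} surround the object and are
magnetic. Passive cloaking and illusions at a distance have been obtained with
negative index materials \cite{MN,Lai,Nguyen}, and invisibility for finitely
many directions with small perturbations of an acoustic index \cite{BCN}. Our
devices are isotropic, nonmagnetic, of positive permittivity and arbitrarily
small. They cancel the incident field on the object, an idea that comes from
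active exterior cloaking \cite{GVMO1}. We also use superdirectivity of small
sources \cite{BdB} and the magnetic dipole resonance of high index particles
\cite{BH,ALZ}. That causality limits cloaking over a band is known
\cite{Miller,MA}, with rigorous quasistatic bounds in \cite{CM}.

The problem at one frequency is solved in section~\ref{sec:single}. Sets of
frequencies are the subject of section~\ref{sec:multi}.
Section~\ref{sec:future} contains a summary and some open questions.

\section{The single frequency problem}
\label{sec:single}

We fix notation in section~\ref{sec:green} and state the result in
section~\ref{sec:form}. Section~\ref{sec:standing} removes radiation damping
from the problem. We build arbitrary multipoles out of dipoles in
section~\ref{sec:multipoles}, and use them in section~\ref{sec:cancel} to
cancel the object and produce the target response. Finally the dipoles are
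replaced by dielectric spheres in section~\ref{sec:spheres}.

\subsection{The dyadic Green function and the free fields}
\label{sec:green}

The wave speed in vacuum is one and $k>0$ is the wavenumber. A compactly
supported polarization $P$ radiates the electric field
\[
 \cG P=(k^2+\nabla\operatorname{div})(G*P),\qquad
 G(x)=\frac{e^{\mi k|x|}}{4\pi|x|},
\]
which solves $\curl\curl E-k^2E=k^2P$. The kernel $\cG(x,y)$ is $k^2$ times
the dyadic Green function. Its imaginary part is the smooth kernel
\begin{equation}\label{eq.gamma}
 \Gamma(x,y)=\frac{k^3}{16\pi^2}\int_{S^2}(I-\theta\theta^\top)
 e^{\mi k\theta\cdot(x-y)}\,\md\theta,\qquad
 \Gamma(x,x)=\frac{k^3}{6\pi}I .
\end{equation}
Let $B$ be an open ball. On $L^2(B)^3$ the operator $\cG$ is bounded and norm
continuous in $k\in\complex$. Moreover $\cG+Q$ is compact, where $0\le Q\le I$
is the compression to $B$ of the projection onto gradients. Indeed the kernel
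of $\cG+Q$ is weakly singular.

We write $(E,F)=\int E\cdot F$, without conjugation, and transposes refer to
this pairing. We also write $v^{\otimes2}E=(v,E)v$ and
$\Im T=(T-T^*)/2\mi$.

The {\em free fields} $\cH(B)$ are the solutions in $L^2(B)^3$ of
$\curl\curl E=k^2E$. They are real analytic in $B$. If $B$ is centered at the
origin, a real orthogonal basis of $\cH(B)$ is given by
\begin{equation}\label{eq.basis}
 M_{lm}=j_l(k|x|)X_{lm}(x/|x|),\qquad N_{lm}=k^{-1}\curl M_{lm},
 \qquad l\ge1,\ |m|\le l,
\end{equation}
where $X_{lm}$ is the normalization in $L^2(S^2)$ of $x\times\nabla Y_{lm}$,
for real spherical harmonics $Y_{lm}$ (see e.g. \cite{CK}). These fields are
superpositions of plane waves, so plane waves span a dense subspace of
$\cH(B)$. Let $\Pi_B$ be the orthogonal projection onto $\cH(B)$. By
\eqref{eq.gamma}, $\Gamma=\Pi_B\Gamma\Pi_B$ is compact and nonnegative. A
distribution $w$ with compact support in $B$ is a bounded functional on
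$\cH(B)$. We denote its representative by $\Pi_Bw$, or simply by $w$ in
expressions such as $w^{\otimes2}$.

\subsection{Mathematical formulation of the single frequency problem}
\label{sec:form}

A {\em medium} is a complex symmetric matrix function $\chi\in L^\infty$ with
compact support in $B$. Its permittivity is $I+\chi$ and its permeability is
one. It is passive if $\Im\chi\ge0$ and lossless if $\chi$ is real.

For $e\in\complex^3$ let $d_e$ be the electric dipole $e\delta_0$. A subscript
$y$ denotes translation to the point $y$. An isotropic {\em polarizable
dipole} has a position $y$ and a scalar polarizability $\alpha\ne0$. It is
passive if $\Im(1/\alpha)\le-k^3/6\pi$, and lossless in case of equality. We
also need magnetic dipoles, for which $d_e=k^{-1}\curl(e\delta_0)$. The dipoles
in one configuration are all of the same kind, and for both kinds
\begin{equation}\label{eq.dipcoup}
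 (d_{e,x},\cG d_{f,y})=e\cdot\cG(x,y)f,\qquad x\neq y .
\end{equation}

A {\em configuration} in $B$ consists of a passive medium $\chi$ and of
passive dipoles at distinct points $y_1,\dots,y_N\in B$ outside its support.
An incident field $E\in\cH(B)$ induces the source $S=P+\sum_m d_{p_m,y_m}$,
which is given by the Lippmann--Schwinger and Foldy--Lax equations
\begin{equation}\label{eq.system}
 P=\chi(E+\cG S),\qquad
 e\cdot p_m=\alpha_m\big(d_{e,y_m},\,E+\cG(S-d_{p_m,y_m})\big)
 \quad\text{for all } e .
\end{equation}
The configuration is {\em well posed} if the operator of this system is
invertible on $L^2(B)^3\times\complex^{3N}$. Its {\em response} is then the
operator $T$ on $\cH(B)$ defined by $TE=\Pi_BS$.

The response contains all measurements made outside $B$. For a source with
polarization $p$ at $x_s$ and a receiver with polarization $q$ at $x_r$, the
scattered field that is recorded is
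\begin{equation}\label{eq.array}
 \big(\cG(\cdot,x_r)q,\;T\,\cG(\cdot,x_s)p\big).
\end{equation}
Hence a small error in $\|T\|$ gives a uniformly small error in the data, on
any array at a positive distance from $B$ and in the far field.

The operator $T$ is compact because the configuration lies in a compact subset
of $B$, and it is symmetric because $\cG$ and $\chi$ are. Computing
$\Im(S,\overline E)$ from \eqref{eq.system} gives the sum of the radiated power
$(\Gamma S,\overline S)$ and of the absorbed power. Thus $T$ belongs to the
closed set
\[
 \cP(B)=\{T \text{ compact on } \cH(B)\;:\;T^\top=T,\ \ \Im T\ge T^*\Gamma T\}.
\]
Lossless configurations give elements of the closed subset $\cP_0(B)$ on which
$\Im T=T^*\Gamma T$. Our first result says that there is no other constraint.

\begin{theorem}[Synthesis at one frequency]\label{thm.single}
Let $B_0$ and $U$ be balls whose closures are disjoint and contained in $B$.
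Let the object $\chi_0$ be a well posed passive medium with compact support in
$B_0$, possibly zero. Let $T_*\in\cP(B)$ and $\eta>0$.
\begin{itemize}
\item[(a)] There are finitely many passive isotropic electric dipoles in $U$
that form, together with the object, a well posed configuration with
$\|T-T_*\|<\eta$.
\item[(b)] There are points $y_1,\dots,y_N\in U$ such that the following holds
for every sufficiently large $\varepsilon>0$. There are disjoint homogeneous
spheres in $U$ with centers $y_m$, radii $\rho_m$ and permittivities
$\varepsilon+\mi\sigma_m$, where
\[
 \rho_m=\frac{\pi+o(1)}{k\sqrt\varepsilon},\qquad
 0\le\sigma_m=\cO(\varepsilon^{-1/2})\qquad\text{as }\varepsilon\to\infty,
\]
that form, together with the object, a well posed medium with
$\|T-T_*\|<\eta$.
\end{itemize}
If $T_*\in\cP_0(B)$, the dipoles can be taken lossless and the $\sigma_m$ zero,
even if the object is absorbing.
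\end{theorem}

With $\chi_0=0$, the theorem says that the closure of the responses of passive
media in $U$ is $\cP(B)$, and that the closure for lossless media is
$\cP_0(B)$. Neither depends on $U$. With $T_*=0$, it says that spheres of a
single real permittivity cloak the object from the outside. If $T_*$ is the
response of another scene in $B$, then by \eqref{eq.array} any image that
depends continuously on the data, such as the Kirchhoff image, shows that
scene.

\begin{remark}
The permittivity in (b) cannot stay bounded. Suppose that $0\le\chi\le\Lambda$
is supported in a ball of radius $r$ about a fixed point of $B$. There
$\|\cG+Q\|=\cO(k^2r^2)$ and $Q\ge0$, so $\|T\|=\cO(\Lambda r^3)$ once $kr$ and
$\Lambda k^2r^2$ are small.
\end{remark}

\subsection{Standing wave responses}
\label{sec:standing}

For real $s$ let $\lambda=s+\mi$. The kernel $\cG_s=\cG-\lambda\Gamma$ is real
and symmetric. It is another fundamental solution, and it also satisfies
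\eqref{eq.dipcoup}. In \eqref{eq.system} we replace $\cG$ by $\cG_s$, and
$\alpha_m$ by the {\em strength} $t_m$ defined by
\[
 1/t_m=1/\alpha_m+\lambda k^3/6\pi .
\]
Every $t_m\ne0$ with $\Im t_m\ge0$ comes from a passive dipole, which is
lossless if $t_m$ is real. We call the configuration {\em regular} if the
operator of the modified system is invertible, and we denote the corresponding
response by $K$.

The original system is the modified one with $E$ replaced by
$E+\lambda\Gamma S$. Hence a regular configuration is well posed if and only if
$I-\lambda K\Gamma$ is invertible, and then
\begin{equation}\label{eq.KT}
 T=(I-\lambda K\Gamma)^{-1}K .
\end{equation}
In the same way, a well posed configuration is regular if and only if
$I+\lambda T\Gamma$ is invertible. As $T\Gamma$ is compact, this excludes at
most countably many $s$. We fix $s$ such that the object is regular and
$I+\lambda T_*\Gamma$ is invertible, and we set
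\[
 K_*=(I+\lambda T_*\Gamma)^{-1}T_*=T_*(I+\lambda\Gamma T_*)^{-1}.
\]
This operator is compact and symmetric. For $E=(I+\lambda\Gamma T_*)F$ we have
\[
 \Im(K_*E,\overline E)=\Im(T_*F,\overline F)-(\Gamma T_*F,\overline{T_*F}).
\]
Thus $\Im K_*\ge0$, and $K_*$ is real if $T_*\in\cP_0(B)$. The right hand side
of \eqref{eq.KT} is continuous near $K_*$ and equals $T_*$ there. It is
therefore enough to approximate $K_*$ by the responses $K$ of regular
configurations.

\begin{lemma}\label{lem.compose}
Let $B_1,\dots,B_n\subset B$ be balls with disjoint closures, each containing a
regular configuration with response $K_j$ on $\cH(B_j)$. On
$\bigoplus_j\cH(B_j)$ let $\mathbf K=\diag(K_j)$, and let $\mathbf G$ have zero
diagonal blocks and off-diagonal blocks given by the kernel $\cG_s$. Let
$\mathbf J$ restrict $\cH(B)$ to the balls $B_j$. The union of the
configurations is regular if and only if $I-\mathbf K\mathbf G$ is invertible,
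and its response is then
\begin{equation}\label{eq.compose}
 K=\mathbf J^\top(I-\mathbf K\mathbf G)^{-1}\mathbf K\mathbf J .
\end{equation}
\end{lemma}

\begin{proof}
For $x\notin\overline{B_j}$ the rows of $\cG_s(x,\cdot)$ belong to $\cH(B_j)$.
So the field that the source $S_j$ in $B_j$ produces in the other balls depends
only on $u_j=\Pi_{B_j}S_j$. After inverting the system in each ball, the
remaining equation is $u=\mathbf K(\mathbf JE+\mathbf Gu)$, and
$\Pi_BS=\mathbf J^\top u$.
\end{proof}

We call \eqref{eq.compose} the {\em composite} of the $K_j$, whether or not
these operators are responses. The condition that it is defined is open, and it
depends continuously on the $K_j$.

\subsection{Multipoles from dipoles}
\label{sec:multipoles}

We fix the kind of the dipoles. Let $\mT=\real$ if $T_*\in\cP_0(B)$, and
$\mT=\{\Im t\ge0\}$ otherwise. An operator on $\cH(B')$ is {\em attainable} in
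the ball $B'$ if it is a norm limit of responses $K$ of regular configurations
in $B'$ that consist only of dipoles with strengths in $\mT$. Limits of
attainable operators are attainable. So are their composites, by
lemma~\ref{lem.compose}.

Let $\cM$ be the real span of all derivatives of the dipoles $d_e$,
$e\in\real^3$. Its elements are the {\em multipoles}.

\begin{lemma}\label{lem.multipole}
For every $v\in\cM$, $t\in\mT$, ball $B'$ and point $y\in B'$, the operator
$t\,v_y^{\otimes2}$ is attainable in $B'$.
\end{lemma}

\begin{proof}
Call $v$ {\em realizable} if the conclusion holds for $v$. We may take $y=0$
and $t\ne0$. Realizable multipoles are closed under multiplication by real
numbers and under limits in finite dimensional subspaces of $\cM$.

{\em Step 1: dipoles with one axis.} Let $e$ be a unit vector and $z=\delta e$,
with $\delta\to0^+$. Complete $e$ to an orthonormal basis. Each vector $f$ of
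this basis is an eigenvector of $\cG_s(0,z)$, with a real eigenvalue $g_f$. We
have $4\pi\delta^3g_e\to2$, and $4\pi\delta^3g_f\to-1$ for $f\ne e$. Place two
isotropic dipoles of strength $1/\beta$ at $0$ and $z$, where $\beta=g_e+2/t$.
Their response is
\[
 \sum_f\sum_\pm\frac{(d_{f,0}\pm d_{f,z})^{\otimes2}}{2(\beta\mp g_f)} .
\]
The term with $f=e$ and the upper sign tends to $t\,d_e^{\otimes2}$. The other
terms are $\cO(\delta^3)$. Hence $d_e$ is realizable.

{\em Step 2: the coupling of two multipoles.} For $v\in\cM$ define the
tangential field $\widehat v$ on $S^2$ by
$(v,pe^{\mi k\theta\cdot x})=\widehat v(\theta)\cdot p$ for $p\perp\theta$. If
$\widehat v\equiv0$, then $v$ and its derivatives vanish on free fields, and
$v$ can be ignored. Say that $v$ and $w$ are {\em linked} if
$\widehat v\cdot\overline{\widehat w}\not\equiv0$. There is a real polynomial
$A$ such that, for $z\ne0$,
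\[
 g(z):=(v_0,\cG_sw_z)=A(\partial)(\Re G-s\Im G)(z),\qquad
 (v_0,\Gamma w_z)=A(\partial)\Im G(z).
\]
By \eqref{eq.gamma}, the last function is a nonzero multiple of the Fourier
transform of the measure $\widehat v\cdot\overline{\widehat w}\,\md\theta$. So
if $v$ and $w$ are linked, $A(\partial)$ is not divisible by $\Delta+k^2$.
Modulo $\Delta+k^2$ it is then a sum $Y_0(\partial)+\dots+Y_L(\partial)$, where
$Y_l$ is a homogeneous harmonic polynomial of degree $l$ and $Y_L\ne0$.
Hobson's formula $Y_l(\partial)f(r)=Y_l(z)(r^{-1}\partial_r)^lf(r)$, with
$r=|z|$, gives
\[
 g(\delta e)=\delta^{-L-1}\big(c_LY_L(e)+\cO(\delta)\big),\qquad c_L\ne0 .
\]
Thus $|g(\delta e)|\to\infty$ as $\delta\to0^+$, for a dense set of unit
vectors $e$.

{\em Step 3: a resonant pair.} Let $v,w$ be realizable and linked. Take
$z=\delta e$ with $e$ as in step 2, and let $g=g(z)$. For real $a,b\ne0$ set
\[
 \beta_1=\frac{bg}{a},\qquad \beta_2=\frac{ag}{b}+\frac1{tb^2}.
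\]
In both cases below $\beta_1$ and $\beta_2$ are nonzero for small $\delta$, and
$1/\beta_1,1/\beta_2\in\mT$. A direct computation gives
\[
 \begin{pmatrix}\beta_1&-g\\-g&\beta_2\end{pmatrix}^{-1}
 =t\begin{pmatrix}a^2&ab\\ab&b^2\end{pmatrix}
 +\begin{pmatrix}a/(bg)&0\\0&0\end{pmatrix}.
\]
Hence the composite of $\beta_1^{-1}v_0^{\otimes2}$ and
$\beta_2^{-1}w_z^{\otimes2}$, placed in small disjoint balls, is the attainable
operator
\[
 t\,(av_0+bw_z)^{\otimes2}+\frac{a}{bg}\,v_0^{\otimes2}.
\]
Take $a=b=1$ and let $\delta\to0$. This shows that $v+w$ is realizable. Next,
any $v$ with $\widehat v\not\equiv0$ is linked to itself. Take $w=v$ and
$b=-a=1/\delta$. This shows that $\partial_ev$ is realizable for a dense set of
$e$, hence for all $e$.

{\em Step 4: sums of multipoles that are not linked.} Let $v,w$ be realizable
and not linked, with $\widehat v,\widehat w\not\equiv0$. The real vectors $e$
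for which $d_e$ is not linked to $v$ form a proper subspace, because the
vectors $\widehat{d_e}(\theta)$ span the tangent plane at $\theta$. The same
holds for $w$. Choose $d_e$ linked to both. For real $\tau\ne0$, step 3 shows
that $v+\tau d_e$ is realizable. It is linked to $w$, so $v+\tau d_e+w$ is
realizable. Letting $\tau\to0$, so is $v+w$.

The realizable multipoles therefore form a vector space that contains the
dipoles and is closed under differentiation. This space is $\cM$.
\end{proof}

\subsection{Cancelling the object and producing the target}
\label{sec:cancel}

Three features of a multipole in $U$ matter: how it couples to incident fields,
what field it produces on the object, and how it couples to other multipoles.
The next lemma says that they can be chosen independently.

\begin{lemma}\label{lem.runge}
Let $y_1,\dots,y_j$ be distinct points of $U$. For $i<j$, let $w_i$ be a
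multipole at $y_i$ with $\Pi_Bw_i\ne0$. As $w$ ranges over the multipoles at
$y_j$, the triples
\[
 \Big(\Pi_Bw,\ \ \cG_sw|_{B_0},\ \ \big((w_i,\cG_sw)\big)_{i<j}\Big)
\]
are dense among the real elements of
$\cH(B)\times\cH(B_0)\times\complex^{j-1}$.
\end{lemma}

\begin{proof}
Suppose that a real triple $(E,f,c)$ is orthogonal to all of them, and set
\[
 Z=E+\cG_sf+\sum_{i<j}c_i\cG_sw_i\quad\text{in } B .
\]
By the symmetry of $\cG_s$, $(w,Z)=0$ for every multipole $w$ at $y_j$. Hence
$Z$ or $\curl Z$, depending on the kind of dipoles, vanishes to infinite order
at $y_j$. On the connected set
$B\setminus(\overline{B_0}\cup\{y_1,\dots,y_{j-1}\})$ the field $Z$ is analytic
and $k^2Z=\curl\curl Z$. So it vanishes there.

Thus $Z=Z_0+\sum_{i<j}Z_i$, where the distributions $Z_0$ and $Z_i$ are
supported in $\overline{B_0}$ and $\{y_i\}$. They satisfy
\[
 (\curl\curl-k^2)Z_0=k^2f,\qquad(\curl\curl-k^2)Z_i=k^2c_iw_i .
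\]
Pairing these equations with plane waves shows that $f$ and the $c_iw_i$ vanish
on all plane waves. By density $f=0$ and $c_i=0$. Then $E=Z$ vanishes on an
open set, so $E=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm.single}(a)]
The argument applies to both kinds of dipoles. Let $K_0$ be the standing wave
response of the object on $\cH(B_0)$. Let $J:\cH(B)\to\cH(B_0)$ be the
restriction, and fix $\eta'>0$.

Since $J^\top K_0J$ is compact, there are real orthonormal fields
$E_1,\dots,E_m\in\cH(B)$ such that the projection $\Pi$ onto their span
satisfies
\[
 \|(I-\Pi)J^\top K_0J(I-\Pi)\|<\eta'.
\]
Apply the spectral theorem to $\Re K_*$ and to $\Im K_*\ge0$. This gives real
fields $F_1,\dots,F_r$ and nonzero numbers $\tau_1,\dots,\tau_r\in\mT$ with
$\|K_*-\sum_l\tau_lF_l^{\otimes2}\|<\eta'$.

Consider $n=2m+r$ multipoles $w_j$ at distinct points of $U$, with nonzero
strengths $t_j\in\mT$. Set $a_j=\Pi_Bw_j$ and $b_j=\cG_sw_j|_{B_0}$. Set
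$C_{ij}=(w_i,\cG_sw_j)$ for $i\ne j$, and $C_{jj}=0$. The composite of $K_0$
and of the operators $t_jw_j^{\otimes2}$ is found by solving
\begin{equation}\label{eq.device}
 u=K_0\Big(JE+\sum_jq_jb_j\Big),\qquad
 \frac{q_i}{t_i}=(a_i,E)+(b_i,u)+\sum_jC_{ij}q_j,
\end{equation}
for $u\in\cH(B_0)$ and $q\in\complex^n$. It maps $E$ to
$J^\top u+\sum_jq_ja_j$. After eliminating $u$, this is an $n\times n$ linear
system whose coefficients depend continuously on $(a,b,C)$.

We first solve \eqref{eq.device} for ideal values of the parameters. Take
$C=0$, and let the triples $(a_j,b_j,t_j)$ be
\[
 \Big(\frac{E_i}{\sqrt2},\ \mp\frac{JE_i}{\sqrt2},\ \pm1\Big)
 \quad(1\le i\le m),\qquad
 (F_l,\ 0,\ \tau_l)\quad(1\le l\le r).
\]
Denote by $q_i^\pm$ the unknowns of the $i$-th pair. The sum and the difference
of their two equations are
\[
 \frac{q_i^+-q_i^-}{\sqrt2}=(E_i,E),\qquad
 \frac{q_i^++q_i^-}{\sqrt2}=-(JE_i,u).
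\]
The first gives $\sum_jq_jb_j=-J\Pi E$, so that $u=K_0J(I-\Pi)E$. In other
words, the pairs cancel the main part of the incident field on the object. By
the second, the pairs contribute $-\Pi J^\top u$ to the output. The remaining
unknowns are $\tau_l(F_l,E)$. Hence the system has a unique solution, and the
output is given by the operator
\begin{equation}\label{eq.ideal}
 (I-\Pi)J^\top K_0J(I-\Pi)+\sum_l\tau_lF_l^{\otimes2},
\end{equation}
which is within $2\eta'$ of $K_*$.

By lemma~\ref{lem.runge} we can choose $w_1,\dots,w_n$ one after the other,
with $a_j\ne0$, so that $(a,b,C)$ is as close as we wish to its ideal value.
The composite is then defined and within $\eta'$ of \eqref{eq.ideal}. By
lemma~\ref{lem.multipole}, each $t_jw_j^{\otimes2}$ is attainable in a small
ball about its position. We take these balls in $U$ with disjoint closures.
Lemma~\ref{lem.compose} gives a regular configuration, made of the object and
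of dipoles in $U$ with strengths in $\mT$, for which $\|K-K_*\|<4\eta'$. For
$\eta'$ small enough, \eqref{eq.KT} completes the proof.
\end{proof}

\subsection{Dipoles from dielectric spheres}
\label{sec:spheres}

A small sphere of high permittivity, near its first resonance, behaves as a
magnetic dipole. Its radius can be tuned to give this dipole any strength.

\begin{lemma}\label{lem.mie}
Let $t\ne0$ with $\Im t\ge0$, and let $B'$ be a ball with center $y$. For every
sufficiently large $\varepsilon$ there is a regular homogeneous sphere with
center $y$, radius $\rho=(\pi+o(1))/(k\sqrt\varepsilon)$ and permittivity
$\varepsilon+\mi\sigma$, where $0\le\sigma=\cO(\varepsilon^{-1/2})$, with the
following property. As $\varepsilon\to\infty$, its response $K$ on $\cH(B')$
converges in norm to that of the isotropic magnetic dipole of strength $t$ at
$y$. If $t$ is real, then $\sigma=0$.
\end{lemma}

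The proof is a computation with the Mie series, given in
appendix~\ref{app:mie}.

\begin{proof}[Proof of theorem~\ref{thm.single}(b)]
Take the regular configuration constructed in the proof of (a), with magnetic
dipoles. By lemma~\ref{lem.compose}, its response is the composite of $K_0$ and
of the responses of the single dipoles, in small balls about their positions.
Replace each dipole by the sphere of lemma~\ref{lem.mie}, with the same
$\varepsilon$ for all of them. By lemma~\ref{lem.compose} again, the resulting
medium is regular for large $\varepsilon$, and its response converges to that
of the configuration. We conclude with \eqref{eq.KT}.
\end{proof}

\section{The multi-frequency problem}
\label{sec:multi}

We now ask whether a device can work at many frequencies at once. The problem
and its solution are stated in section~\ref{sec:form:multi}. The device is
constructed in section~\ref{sec:null}, and the obstruction is proved in
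section~\ref{sec:positive}.

\subsection{Mathematical formulation of the multi-frequency problem}
\label{sec:form:multi}

Let $\Omega\subset(0,\infty)$ be a nonempty compact set of wavenumbers, with
Lebesgue measure $|\Omega|$. A {\em causal medium} is an analytic function
$k\mapsto\chi(\cdot,k)$ on $\Im k>0$, whose values are media supported in a
fixed compact subset of $B$. We require that $\Im(k\chi)\ge0$, that
$\chi(\cdot,\mi\kappa)$ be real for $\kappa>0$, and that $\chi$ extend
continuously in $L^\infty$ to the points of $\Omega$. It follows that
$\chi(\cdot,\mi\kappa)\ge0$ and that $\chi$ is passive on $\Omega$. Sums of
causal media are causal. Examples are frequency independent real $\chi\ge0$,
and the Debye and Lorentz models without poles on $\Omega$.

To compare frequencies we extend the response $T(\chi;k)$ by zero to an
operator on $L^2(B)^3$. The normalized fields \eqref{eq.basis} are continuous
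in $k$. On compact subsets of $B$ they are geometrically small in $l$, locally
uniformly in $k$. Hence $\Pi_B$, followed by restriction to a compact subset,
is norm continuous in $k$. For media supported in a fixed compact set, well
posedness is therefore an open condition on
$(\chi,k)\in L^\infty\times(0,\infty)$, and $T(\chi;k)$ is norm continuous.

\begin{theorem}[Synthesis on a set of frequencies]\label{thm.multi}
Let $U$ be a ball with $\overline U\subset B$, and let $\chi_0$ be a causal
medium.
\begin{itemize}
\item[(a)] Suppose that $|\Omega|=0$. Assume that $\chi_0$ is well posed on
$\Omega$ and supported in a ball $B_0$ as in theorem~\ref{thm.single}. Let
$T_*(k)\in\cP(B)$ be norm continuous in $k\in\Omega$, and let $\eta>0$. There is
an isotropic causal medium $\chi_1$ supported in $U$ such that $\chi_0+\chi_1$
is well posed on $\Omega$ and
\[
 \sup_{k\in\Omega}\|T(\chi_0+\chi_1;k)-T_*(k)\|<\eta .
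\]
It is piecewise constant in $x$, rational in $k$, and zero at $k=\infty$. If
$T_*(k)\in\cP_0(B)$ for all $k\in\Omega$, it can be taken lossless.
\item[(b)] Suppose that $|\Omega|>0$ and that $\chi_0$ is not supported in
$\overline U$. There is $c>0$ such that
\[
 \sup_{k\in\Omega}\|T(\chi_0+\chi_1;k)-T(\chi_2;k)\|\ge c
\]
for all causal media $\chi_1$ in $B$ and $\chi_2$ supported in $\overline U$
for which $\chi_0+\chi_1$ and $\chi_2$ are well posed on $\Omega$.
\end{itemize}
\end{theorem}

Part (a) covers any finite sampling of a frequency band. Taking $\chi_2=0$ in
(b) shows that no nonzero object can be cloaked to arbitrary accuracy on a set
of positive measure. Taking $\chi_1=0$ shows that an object outside
$\overline U$ cannot be impersonated from inside $U$. The constant $c$ involves
no bound on the contrast of $\chi_1$ or $\chi_2$. Thus measure zero is the exact
condition, both for cloaking and for impersonation.

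\subsection{Frequency sets of measure zero}
\label{sec:null}

We need a causal material that is switched on at some frequencies of $\Omega$
and off at the others. The following is a rational version of the classical
construction of peak functions for null sets (see e.g. \cite{Garnett}).

\begin{lemma}\label{lem.switch}
Let $|\Omega|=0$, and let $\Omega$ be the disjoint union of compact sets
$\Omega'$ and $\Omega''$. Let $f(k)=1/(a-\mi\gamma k)$ with $a>0$ and
$\gamma\ge0$. There are rational functions $h$ that are arbitrarily close to $f$
on $\Omega'$ and to zero on $\Omega''$, uniformly, and that satisfy
$\Im(kh)>0$ for $\Im k>0$, $h(\mi\kappa)>0$ for $\kappa>0$, and $h(\infty)=0$.
If $\gamma=0$, they are real on $\Omega$.
\end{lemma}

\begin{proof}
We may assume that $\Omega'$ is not empty. Cover it by the interiors of
finitely many disjoint intervals $[a_i,b_i]\subset(0,\infty)$ of small total
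length, each of which meets $\Omega'$. For $M>0$ let
\[
 g(k)=M\Big(1-\prod_i\frac{a_i^2-k^2}{b_i^2-k^2}\Big)
 =M\sum_i\frac{c_i}{b_i^2-k^2}.
\]
The residues $c_i$ are positive because the intervals are disjoint, and
expanding at infinity gives $\sum_ic_i=\sum_i(b_i^2-a_i^2)$. The product is
negative inside the intervals, so $g>M$ on $\Omega'$. For fixed $M$, $g$ tends
to zero uniformly on $\Omega''$ as the total length tends to zero.

Set $h=(1/g+1/f)^{-1}$. Choosing first $M$ large and then the total length small
gives the two approximations. For $\Im k>0$, both $1/(kg)$ and $1/(kf)$ have
negative imaginary part, so $\Im(kh)>0$. The other properties are immediate.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm.multi}(a)]
For each $k_0\in\Omega$, theorem~\ref{thm.single}(b) gives spheres in $U$ that
achieve an error less than $\eta/2$ at $k_0$. The susceptibility of each sphere
has positive real part and nonnegative imaginary part. It is therefore the value
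at $k_0$ of a function $f$ as in lemma~\ref{lem.switch}, with $\gamma=0$ in the
lossless case. Give each sphere this susceptibility $f(k)$. By continuity, the
resulting device gives a well posed medium and an error less than $\eta/2$ for
all $k\in\Omega$ near $k_0$.

The compact set $\Omega$ has empty interior. Cutting it at points of its
complement, we split it into finitely many disjoint compact sets $\Omega_j$, on
each of which one of these devices works. In device $j$, replace each $f$ by a
function $h$ from lemma~\ref{lem.switch} with $\Omega'=\Omega_j$. Let $\chi_1$
be the sum of the modified devices, which may overlap. It is causal. For
$k\in\Omega_j$ it is as close as we wish in $L^\infty$ to device $j$, uniformly
in $k$. The conclusion follows from continuity and the compactness of
$\Omega_j$.
\end{proof}

\subsection{Frequency sets of positive measure}
\label{sec:positive}

As in \cite{CM}, the obstruction comes from a Herglotz function. We compare
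media at an imaginary frequency, where the response is monotone, and we separate
them with localized potentials in the sense of \cite{Gebauer}.

\begin{proof}[Proof of theorem~\ref{thm.multi}(b)]
Let $j$ be a real smooth current with compact support outside $\overline B$, to
be chosen below. For a causal medium $\chi$ and $\Im k>0$, the equation
\[
 k^{-1}\curl\curl E-k(I+\chi)E=j
\]
has a unique solution in $H(\curl,\real^3)$ by the Lax--Milgram lemma. The
function $F_\chi(k)=(j,E)$ is analytic, and pairing the equation with
$\overline E$ shows that $\Im F_\chi\ge0$. The field $E$ solves
\eqref{eq.system} with incident field $\cG j/k$. If $\chi$ is well posed on
$\Omega$, then $F_\chi$ is continuous up to the points of $\Omega$, and there
\begin{equation}\label{eq.F}
 kF_\chi(k)=(j,\cG j)+\big(\cG j,T(\chi;k)\cG j\big).
\end{equation}

{\em Step 1: a gap at an imaginary frequency.} By analyticity there is
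$\kappa>0$ such that $\chi_0(\cdot,\mi\kappa)$ is not supported in
$\overline U$. In this step all media are evaluated at $k=\mi\kappa$. We have
$F_\chi(\mi\kappa)=\mi\,m(\chi)$, where
\[
 m(\chi)=\max_e\big\{2(j,e)-q(e)-\kappa(\chi e,e)\big\}\ge0,\qquad
 q(e)=\kappa^{-1}\|\curl e\|^2+\kappa\|e\|^2,
\]
and $e$ ranges over real fields in $H(\curl,\real^3)$. Let $e_j$ be the maximizer
for $\chi=0$. Then
\begin{equation}\label{eq.min}
 m(0)-m(\chi)=\min_e\big\{q(e-e_j)+\kappa(\chi e,e)\big\}.
\end{equation}

Choose balls $U'\supset\overline U$ and $V$ whose closures are disjoint and
contained in $B$, such that $\chi_0$ is not zero on $V$. Since $\chi_1\ge0$,
dropping the curl term in \eqref{eq.min} and minimizing pointwise gives
\begin{equation}\label{eq.lower}
 m(0)-m(\chi_0+\chi_1)\ge\kappa\int_V e_j\cdot\chi_0(I+\chi_0)^{-1}e_j .
\end{equation}
Let $\zeta\in C_c^\infty(U')$ equal one near $\overline U$. Testing
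\eqref{eq.min} with $e=(1-\zeta)e_j$, and using interior estimates for
$(\Delta-\kappa^2)e_j=0$, we get
\begin{equation}\label{eq.upper}
 m(0)-m(\chi_2)\le q(\zeta e_j)\le C\|e_j\|^2_{L^2(U')},
\end{equation}
with $C$ independent of $\chi_2$ and $j$.

The fields $e_j$ approximate in $L^2(U'\cup V)$ any real solution of
$\curl\curl e+\kappa^2e=0$ defined near $\overline{U'}\cup\overline V$. Indeed,
let $f\in L^2(U'\cup V)^3$ be real and orthogonal to all $e_j$. By symmetry the
vacuum field $e_f$ of the current $f$ vanishes outside $B$. By analyticity it
vanishes outside $\overline{U'}\cup\overline V$. Hence
$f=(\kappa^{-1}\curl\curl+\kappa)e_f$ is orthogonal to every such solution.

Apply this to the solution that is zero near $\overline{U'}$ and equal to
$p\,e^{\kappa\theta\cdot x}$ near $\overline V$. Here $\theta\perp p$ is a unit
vector, and $p$ is chosen so that $\chi_0p$ is not zero on $V$. We obtain a
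current $j$ for which the right hand side of \eqref{eq.lower} exceeds that of
\eqref{eq.upper}. For this $j$ there is $c_0>0$, independent of $\chi_1$ and
$\chi_2$, such that
\begin{equation}\label{eq.gap}
 0\le m(\chi_0+\chi_1)\le m(\chi_2)-c_0,\qquad m(\chi_2)\le m(0).
\end{equation}

{\em Step 2: the gap is seen on $\Omega$.} The function
\[
 \Phi=\frac1{F_{\chi_0+\chi_1}+\mi}-\frac1{F_{\chi_2}+\mi}
\]
is analytic and bounded by $2$ in the upper half plane. By \eqref{eq.gap},
$|\Phi(\mi\kappa)|\ge c_0(1+m(0))^{-2}$. Let $D$ be the supremum in the
statement. By \eqref{eq.F}, $|\Phi|\le C_1D$ on $\Omega$, where $C_1$ depends
only on $j$, $B$ and $\Omega$. The harmonic measure $\omega$ of $\Omega$ at
$\mi\kappa$ is positive because $|\Omega|>0$. The Poisson inequality for
$\log|\Phi|$ \cite{Garnett} gives
\[
 c_0(1+m(0))^{-2}\le2^{1-\omega}(C_1D)^{\omega},
\]
which is the required lower bound on $D$.
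\end{proof}

\section{Summary and future work}
\label{sec:future}

We found the closure of the responses of polarizable dipoles and of dielectric
media at a fixed frequency. It is described by reciprocity and energy balance
alone. It does not depend on where the scatterers are placed, and every response
in it can still be reached next to a given object. With causal materials the
same is true on a compact set of frequencies exactly when the set has measure
zero. For imaging, this means that data at finitely many frequencies say nothing
stable about the position or even the presence of a scatterer, unless one assumes
a bound on the materials, such as weak scattering. Data on a set of positive
measure do, with no such bound.

Our construction is an existence proof. The device is tailored to the object and
to the target, it must be finely tuned, and we give no estimate of the number of
spheres or of their permittivity in terms of $\eta$. Such estimates would tell
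how much prior knowledge an imaging method needs. We have also not described the
closure of the responses over a whole band, where the finite speed of
propagation must enter.

\appendix

\section{Proof of lemma \ref{lem.mie}}
\label{app:mie}

\begin{proof}
Take $y=0$. It is enough to treat a ball $B'$ whose radius $r$ satisfies
$kr\le1$. In this proof $\epsilon$ is the complex permittivity of the sphere,
$\xi=k\rho$ and $u=\xi\sqrt\epsilon$. Let
\[
 \psi_l(\xi)=\xi j_l(\xi),\qquad
 \phi_l(\xi)=-\xi\big(y_l(\xi)+sj_l(\xi)\big),\qquad
 L_l(u)=\frac{u\psi_l'(u)}{\psi_l(u)},
\]
where $j_l,y_l$ are the spherical Bessel functions. We have
$\psi_l\phi_l'-\psi_l'\phi_l=-1$ and $L_l(u)+l=u\psi_{l-1}(u)/\psi_l(u)$.

{\em The Mie coefficients.} Let $W$ range over the basis \eqref{eq.basis}. Let
$\widetilde W$ be obtained from $W$ by replacing $j_l(\xi)$ with
$\phi_l(\xi)/\xi$. The addition theorem \cite{CK} gives
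\[
 \Gamma(x,x')=k^3\sum_WW(x)W(x')^\top,\qquad
 \cG_s(x,x')=k^3\sum_W\widetilde W(x)W(x')^\top\quad(|x|>|x'|).
\]
For the incident field $W$, the field outside the sphere is
$W+c_W\widetilde W$. Therefore
\begin{equation}\label{eq.Kdiag}
 KW=\frac{c_W}{k^3\|W\|^2_{L^2(B')}}\,W .
\end{equation}
The transmission conditions \cite{BH} read
\begin{equation}\label{eq.match}
 \xi\,\frac{\psi_l'+c_W\phi_l'}{\psi_l+c_W\phi_l}(\xi)=\Lambda_W,\qquad
 \Lambda_W=\begin{cases}L_l(u),&W=M_{lm},\\ L_l(u)/\epsilon,&W=N_{lm}.\end{cases}
\end{equation}
Solving for $c_W$, with $\psi_l$ and $\phi_l$ evaluated at $\xi$, we get
\begin{equation}\label{eq.cW}
 c_W=-\frac{\psi_l}{\phi_l}\cdot
 \frac{\xi\psi_l'/\psi_l-\Lambda_W}{\xi\phi_l'/\phi_l-\Lambda_W}.
\end{equation}
As $\xi\to0$, the power series of the Bessel functions give, uniformly in
$l\ge1$,
\begin{equation}\label{eq.bessel}
 \frac{\psi_l}{\phi_l}=\frac{\xi^{2l+1}(1+\cO(\xi^2))}{(2l+1)!!\,(2l-1)!!},\quad
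 \frac{\xi\psi_l'}{\psi_l}=l+1+\cO(\xi^2),\quad
 \frac{\xi\phi_l'}{\phi_l}=-l+\cO(\xi^2).
\end{equation}

{\em The resonant modes.} We have $k^{-1}\curl M_{1m}=N_{1m}$, and only the
fields $N_{1m}$ are nonzero at the origin. By \eqref{eq.gamma},
$\sum_mN_{1m}(0)N_{1m}(0)^\top=I/6\pi$. Hence the three modes $M_{1m}$ in
\eqref{eq.Kdiag} give exactly the response of the magnetic dipole of strength $t$
when their coefficient is $c=k^3t/6\pi$.

With this value of $c$, write the left hand side of \eqref{eq.match} as
$-1+R(\xi)$. Then $R(\xi)=\cO(\xi^2)$, and the Wronskian identity gives
\[
 \Im R(\xi)=-\frac{\xi\,\Im c}{|\psi_1+c\phi_1|^2}\le0,\qquad
 \Im R(\xi)=\cO(\xi^3).
\]
The function $L_1(u)+1=u\sin u/\psi_1(u)$ is real for real $u$, and it has a
simple zero at $\pi$ with derivative $-\pi$. So for small $\xi>0$ the equation
$L_1(u)+1=R(\xi)$ has a continuous solution $u(\xi)=\pi+\cO(\xi^2)$, with
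$0\le\Im u=\cO(\xi^3)$. Set $\epsilon(\xi)=u(\xi)^2/\xi^2$. Then
$0\le\Im\epsilon=\cO(\xi)$, and $\epsilon$ is real if $t$ is. The function
$\Re\epsilon(\xi)$ is continuous and tends to infinity as $\xi\to0$. It therefore
takes every sufficiently large value $\varepsilon$, at some
$\xi=(\pi+o(1))/\sqrt\varepsilon$. This fixes $\rho$ and $\sigma=\Im\epsilon$.

{\em The other modes.} For $l\ge1$ the function $\psi_l$ has no zero in
$0<|u|\le4$. Moreover $L_l(u)=l+1+\cO(1/l)$, uniformly for $u$ near $\pi$. Thus
$|L_l(u)|\le Cl$ for $l\ge1$, and $|L_l(u)+l|\ge l/C$ for $l\ge2$. Also
$\Lambda_W=\cO(l/|\epsilon|)$ for $W=N_{lm}$. By \eqref{eq.bessel}, the second
factor in \eqref{eq.cW} is uniformly bounded over all $W$ other than the $M_{1m}$.
Since $kr\le1$, the radial component of $N_{lm}$ and the series for $j_l$ give
\[
 \|N_{lm}\|^2_{L^2(B')}\ge\|M_{lm}\|^2_{L^2(B')}
 \ge\frac{(kr)^{2l}r^3}{C\,(2l+3)\,((2l+1)!!)^2}.
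\]
The corresponding eigenvalues in \eqref{eq.Kdiag} are therefore
$\cO\big(l^2(\rho/r)^{2l+1}\big)$. They tend to zero uniformly in $l$ as
$\rho\to0$, which proves the norm convergence.

{\em Regularity.} On the sphere, $I-(\epsilon-1)\cG_s$ is a compact perturbation
of $I+(\epsilon-1)Q$, which is invertible because $\Re\epsilon>1$. An element of
its kernel gives a solution of the transmission problem with only the fields
$\widetilde W$ outside. This solution is zero because none of the denominators in
\eqref{eq.cW} vanishes. For the modes $M_{1m}$, this follows from
\eqref{eq.match} and the Wronskian identity. Hence the sphere is regular.
\end{proof}

\end{document}
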